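# Lifting with small Index gadgets and strongly exponential monotone circuit lower bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two lifting theorems for the Index gadget. First, deterministic query complexity lifts to communication complexity with a gadget of size $O(\log^2 n)$, for every search problem on $n$ bits. The previous general bound was near-linear in $n$. Second, resolution width $w$ lifts to dag-like communication with a gadget of size $\mathrm{poly}(n/w)$, which is constant when the width is linear.

The second theorem gives an explicit $N$-variable monotone function in P whose monotone circuit complexity is $2^{\Omega(N)}$. The previous record for any explicit function was $2^{N^{1/2-o(1)}}$. We also obtain strongly exponential lower bounds for clique and for cutting planes. Finally, we prove the disperser conjecture of Lovett, Meka, Mertz, Pitassi and Zhang for gadgets of size $(1+\varepsilon)\log n$, matching the counterexample of Beame and Koroth.

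## 1. Results

Logarithms are to base 2. For $x\in[m]^n$ and $y\in\{0,1\}^{[n]\times[m]}$, write $y|_x=(y_{1,x_1},\dots,y_{n,x_n})$.

A *search problem* is a relation $S\subseteq\{0,1\}^n\times O$ in which every input has a valid output. This includes total and partial functions. In $S\circ\mathrm{IND}_m$, Alice holds $x$, Bob holds $y$, and they must find an output that is valid for $y|_x$.

Beame and Koroth [BK23] describe the goal of reducing the gadget size $m$ to polylogarithmic or constant. Their main concrete motivation is a near-optimal lower bound for monotone circuits.

### 1.1 Deterministic lifting

Let $D^{dt}$ and $D^{cc}$ denote deterministic query and communication complexity. Raz and McKenzie [RM99] and Göös, Pitassi and Watson [GPW18] proved $D^{cc}(S\circ\mathrm{IND}_m)=\Theta(D^{dt}(S)\log m)$ for $m=\mathrm{poly}(n)$.

Lovett et al. [LMMPZ22] reduced $m$ to near-linear in $n$. Variants in which $m$ scales with $D^{dt}(S)$ still require $m\ge D^{dt}(S)$. Constant gadgets were known to lift weaker measures, such as critical block sensitivity [GP18].

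**Theorem 1.** For every search problem $S$ on $n$ bits and every $m$,
$$D^{cc}(S\circ \mathrm{IND}_m)\ \ge\ \frac12\,D^{dt}(S)\,\log\frac{m}{32\lceil\log(mn+2)\rceil\ln(2n)}\ -\ 1 .$$

Let $n\geq2$ and let $C$ be a large constant. Then $m\ge C\log^2n$ gives $D^{cc}\ge D^{dt}(S)-1$, and $m\ge C\log^3 n$ gives $D^{cc}=\Theta(D^{dt}(S)\log m)$.

### 1.2 Dag-like lifting

We use the model of Garg, Göös, Kamath and Sokolov [GGKS20]. A *triangle-dag* for $S\circ\mathrm{IND}_m$ is a rooted dag of out-degree at most two. Each node $u$ has, for each $x$, a set $Y_u(x)$ of inputs for Bob, subject to the following conditions.

- For fixed $u$, the sets $Y_u(x)$ are totally ordered by inclusion.
- At the root, $Y_u(x)$ contains every $y$.
- At a non-sink $u$ with children $v,v'$ (possibly equal), $Y_u(x)\subseteq Y_v(x)\cup Y_{v'}(x)$.
- Each sink $u$ has an output that is valid for $y|_x$ whenever $y\in Y_u(x)$.

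Rectangle-dags are the special case in which $Y_u(x)$ is either empty or a fixed set $Y_u$.

For a partial assignment $\sigma$, let $|\sigma|$ be the number of variables it assigns. For $w\le n$, a *$w$-adversary* for $S$ is a nonempty family $\mathcal A\subseteq\{0,1,*\}^n$ such that:

- **(A1)** $\mathcal A$ is closed under unassigning variables.
- **(A2)** If $\sigma\in\mathcal A$, $|\sigma|<w$ and $\sigma_i=*$, then some way of assigning variable $i$ extends $\sigma$ to a member of $\mathcal A$.
- **(A3)** For every $\sigma\in\mathcal A$ and $o\in O$, some completion $z$ of $\sigma$ has $(z,o)\notin S$.

For the problem of finding a falsified clause of a CNF, this is the Atserias–Dalmau characterization of resolution width [AD08].

**Theorem 2.** There is a constant $C$ such that the following holds. Suppose $S$ has a $w$-adversary, $4\le w\le n$, and $m\ge(2n/w)^C$. Then every triangle-dag for $S\circ\mathrm{IND}_m$ has more than $m^{\lfloor w/4\rfloor/1000}$ nodes.

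The theorem of [GGKS20] requires $m=\mathrm{poly}(n)$. Its improvements [LMMPZ22, dRV25] require $m\ge w$.

### 1.3 Strongly exponential lower bounds

Monotone circuit lower bounds begin with Razborov [Raz85] and Andreev [And85], and were improved in [AB87, HR00]. The best previous bounds are:

| Function | Lower bound | Source |
|---|---|---|
| In NP, $N$ variables | $2^{N^{1/2-o(1)}}$ | [CKR22] |
| In P, $N$ variables | $2^{N^{1/3-o(1)}}$ | [dRV25] |
| Clique, $N$ vertices | $2^{\Omega(\sqrt N)}$ | follows from [Rao26]; see also [BM25, dRV25] |

See [CFMSY26] for a recent account of the problem of reaching $2^{\Omega(N)}$. That bound was known for monotone *formulas* [PR17].

**Theorem 3.**

1. There is an explicit monotone function on $N$ variables, computable in polynomial time, that requires monotone circuits of size $2^{\Omega(N)}$.
2. For some $k=\Theta(N)$, detecting $k$-cliques in $N$-vertex graphs requires monotone circuits of size $2^{\Omega(N)}$.
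3. There are explicit unsatisfiable constant-width CNFs with $O(N)$ variables and clauses whose cutting planes refutations require $2^{\Omega(N)}$ lines.

Parts 1 and 2 hold even for monotone real circuits. All three bounds are optimal up to the constant in the exponent.

### 1.4 The disperser conjecture

Lovett et al. [LMMPZ22, Conjecture 11] conjectured that if $X$ and $Y$ have entropy deficiency at most $\Delta$, then $\{y|_x:x\in X,\,y\in Y\}$ contains a subcube of codimension $O(\Delta)$. They proved this for near-linear $m$. Beame and Koroth refuted it for $m\le\log n-\omega(1)$. We show that $\log n$ is the threshold. A distribution of deficiency $\Delta$ has support of density at least $2^{-\Delta}$, so it suffices to treat sets.

**Theorem 4.** For every $\varepsilon>0$ there are $c$ and $m_0$ such that the following holds for $m\ge\max(m_0,(1+\varepsilon)\log n)$. If $X\subseteq[m]^n$ and $Y\subseteq\{0,1\}^{[n]\times[m]}$ have density at least $2^{-\Delta}$, then for some $x\in X$ the set $\{y|_x:y\in Y\}$ contains a subcube of codimension at most $c\Delta$.

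Lifting with a constant gadget for *all* search problems remains open, and we do not treat randomized protocols. Sections 2, 3 and 5 are independent of one another and use separate notation. We have not optimized constants.

## 2. Proof of Theorem 1

We eliminate Bob's bits one at a time. Most bits are *released*, which means that Bob may choose their values freely. A few random bits are *kept* and become variables that can be queried. We define a cost that falls when a bit is released and rises when it is kept, and we show that the fall pays for the rise. Alice's input is chosen at the end so that it points to kept bits.

Put
$$k=\lceil\log(mn+2)\rceil,\qquad \lambda=\frac{m}{16k\ln(2n)},\qquad p=\frac1{16\lambda k}=\frac{\ln (2n)}m .$$
We may assume $\lambda>2$, since otherwise the theorem is trivial.

### 2.1 Games

Let $J$ be a set of Bob's bit positions. A *game over $J$* is a finite tree, defined recursively as a nonempty list of *options*. There are four kinds of option. Each has a cost at $y\in\{0,1\}^J$.

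| Option | Data | Cost at $y$ |
|---|---|---|
| Leaf | an output and a set $Y\subseteq\{0,1\}^J$ | $1$ if $y\in Y$, otherwise $\infty$ |
| Bob move | one subgame | the cost of the subgame |
| Alice move | two subgames, selected by a function of $x$ | the sum of their costs |
| Query | a position $j\notin J$ and a subgame for each answer | $\lambda$ times the sum of their costs |

A game whose options have costs $c_1,c_2,\dots$ has cost $(\sum_i c_i^{-k})^{-1/k}\in(0,\infty]$. This is at most $\min_ic_i$.

For $j\in J$ and $Y\subseteq\{0,1\}^J$, let $Y^0,Y^1\subseteq\{0,1\}^{J\setminus\{j\}}$ be the two slices of $Y$. From a game $G$ we form the following games over $J\setminus\{j\}$.

- $G^b$, for $b\in\{0,1\}$, replaces every leaf set $Y$ by $Y^b$.
- $G^{\rm rel}$ replaces every leaf set by $Y^0\cup Y^1$.
- $G^{\rm keep}$ is defined recursively. In each leaf option of $G$, replace $Y$ by $Y^0\cap Y^1$. In each other option, replace every subgame $H$ by $H^{\rm keep}$. Then add one new option: a query of $j$ with subgames $G^0$ and $G^1$.

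**Lemma 5.** Fix $y\in\{0,1\}^{J\setminus\{j\}}$. Let $R_0,R_1,R,Q$ be the costs at $y$ of $G^0,G^1,G^{\rm rel},G^{\rm keep}$. If $R_0$ and $R_1$ are finite, then
$$(1-p)R+pQ\le (R_0+R_1)/2 .$$

*Proof.* Let $t_*=2^{1/k}\le2$. Define $\varphi(t)=1-t^{-k}$ on $[1,t_*]$, and continue $\varphi$ along its tangent line for $t>t_*$. Then $\varphi$ is nonnegative and concave, and $\varphi(t)\le k(t-1)$. Since $\varphi(t_*)=1/2$ and $\varphi'(t_*)=k/(2t_*)\ge1/4$, we also have $\varphi(t)\ge t/4$ for $t\ge t_*$.

Enlarging leaf sets can only lower costs, so $t_b:=R_b/R\ge1$. We prove by induction on $G$ that
$$Q/R\le 1+8\lambda\big(\varphi(t_0)+\varphi(t_1)\big).\tag{1}$$
This implies $Q\le R+8\lambda k(R_0+R_1-2R)$, which is the lemma.

Suppose first that $t=\max(t_0,t_1)>t_*$. The new query option gives $Q/R\le\lambda(t_0+t_1)\le2\lambda t\le8\lambda\varphi(t)$, as required.

Now suppose $t_0,t_1\le t_*$. For an option $o$ of $G$, write $R_b(o)$, $R(o)$, $Q(o)$ for its costs in the derived games. Ignore options with $R(o)=\infty$, since all their costs are infinite. For the others put
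$$\theta_o=(R/R(o))^k,\qquad t_b(o)=R_b(o)/R(o)\in[1,\infty].$$
By the definition of cost,
$$\sum_o\theta_o=1,\qquad\sum_o\theta_o\,t_b(o)^{-k}=t_b^{-k}.\tag{2}$$

Call $o$ *good* if $t_0(o),t_1(o)\le t_*$. Put $q_o=Q(o)/R(o)$ if $o$ is good, and $q_o=4\lambda$ otherwise. We claim that
$$q_o\le1+8\lambda\sum_b\big(1-t_b(o)^{-k}\big).\tag{3}$$

- If $o$ is not good, one summand exceeds $1/2$.
- If $o$ is a good leaf, then $y\in Y^0\cap Y^1$, so $q_o=1$.
- If $o$ is good and not a leaf, its subgames have finite $R_0$ and $R_1$. Apply (1) to them and average with weights proportional to their costs $R$. Concavity of $\varphi$ gives (3).

The new query option costs at most $4\lambda R$, and the options that are not good have total weight at most 1. Hence
$$(Q/R)^{-k}\ \ge\ \sum_{o\text{ good}}\theta_oq_o^{-k}+(4\lambda)^{-k}\ \ge\ \sum_o\theta_oq_o^{-k}\ \ge\ \Big(\sum_o\theta_oq_o\Big)^{-k},$$
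where the last step is Jensen's inequality. So $Q/R\le\sum_o\theta_oq_o$. Now (2) and (3) give (1). ∎

### 2.2 From a protocol to a decision tree

Take a protocol of cost $c$ and regard it as a game over $[n]\times[m]$. A node of Bob becomes a game with two Bob moves. A node of Alice becomes a game with one Alice move. A protocol leaf becomes a game with one leaf option, whose set consists of the $y$ consistent with Bob's messages on the way there. Following Bob's true moves shows that the cost is at most $2^c$ at every $y$.

Process the $mn$ positions in order. Independently for each, replace the current game by $G^{\rm keep}$ with probability $p$ and by $G^{\rm rel}$ otherwise. Let $P$ be the set of positions kept so far. Both operations preserve the following invariant.

> On the path to any leaf option, the moves of Alice and Bob form a root-to-leaf path of the protocol, with the same output. Suppose $y$ lies in the set of this leaf and $u\in\{0,1\}^P$ agrees with the query answers on the path. Then $(y,u)$ extends to a full input for Bob that is consistent with his messages on that protocol path.

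Each step raises the maximum number of options in a subgame by at most one. So this number never exceeds $mn+2\le2^k$.

By Lemma 5, the cost stays finite at every $y$, and its average over uniform $y$ does not increase in expectation. At the end $J=\emptyset$, and the expected cost is at most $2^c$. The set $P$ meets every block $\{i\}\times[m]$ with probability at least $1-ne^{-pm}=1/2$. We can therefore fix an outcome in which $P$ meets every block and the final cost is at most $2^{c+1}$.

Choose $x$ with $(i,x_i)\in P$ for all $i$. On input $z$, define $u\in\{0,1\}^P$ by $u_{i,x_i}=z_i$, with zeros elsewhere. The decision tree walks down the final game. It always takes a cheapest option, follows Alice's moves according to $x$, and answers queries according to $u$.

A cheapest option costs at most twice as much as its game, since there are at most $2^k$ options. A subgame costs at most as much as its option, and at most $1/\lambda$ times as much if the option is a query. So the walk ends at a leaf of finite cost. By the invariant, some $y$ with $y|_x=z$ leads the protocol on $(x,y)$ to that output. The output is therefore valid for $z$.

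A walk with $r$ queries passes through at most $c+r+1$ games and ends at cost 1. Thus
$$1\le 2^{c+1}\cdot2^{c+r+1}\lambda^{-r}.$$
So $r\log(\lambda/2)\le2c+2$, which proves Theorem 1. ∎

## 3. Proof of Theorem 2

For a suitable fixed $x$, we attach a number $a_u\in[0,1]$ to each node. It is $0$ at sinks and at least $1/2$ at the root. Up to small errors and a moderate factor, a node with children $v,v'$ satisfies
$$a_u\lesssim(a_v+a_{v'})^2.$$
The square absorbs the losses at each node, so they do not accumulate with depth.

### 3.1 Parameters and values

Put
$$d=\lfloor w/4\rfloor,\quad M=m^{d/1000},\quad q=m^{-2/5},\quad p=q^2/2,\quad\gamma=4m^{-1/10},\quad\lambda=m^{1/20}.$$
Taking $C$ large ensures that $2en/d\le m^{1/1000}$ and that $m$ exceeds any desired constant. In particular, $M\ge K^d$ for any desired constant $K$. We have
$$(1+\gamma+2\gamma\lambda)^n\le e^{12nm^{-1/20}}\le2^d,\qquad\lambda^d=M^{50}.\tag{4}$$
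Call $\rho\in\{0,1,*\}^n$ *short* if $|\rho|\le d$. There are at most $(2en/d)^d\le M$ short assignments. Fix a $w$-adversary $\mathcal A$.

A *view* is a partial assignment $\omega\in\{0,1,*\}^{[n]\times[m]}$ to Bob's input, with blocks $\omega_1,\dots,\omega_n$. Under the distribution $\mu_r$, each position is independently $0$, $1$ or $*$ with probabilities $r/2$, $r/2$ and $1-r$. We use the two rates $r\in\{p,q\}$, and show the rate as a superscript when it matters.

A *level-$i$ function* is a real function of $(\omega_1,\dots,\omega_i,x_{i+1},\dots,x_n)$. Thus a level-$n$ function depends only on the view, and a level-0 function depends only on $x$. Let $\|\cdot\|$ be the $L^2$ norm for $\omega\sim\mu_r$ and an independent uniform $x$. For a level-$i$ function $f$ and a bit $b$, define the level-$(i-1)$ function
$$E_bf=\mathbb E_{\omega_i\sim\mu_r}[\,f\mid\omega_{i,x_i}=b\,].$$

**Lemma 6.** $\|E_bf\|\le(1+\gamma)\|f\|$ and $\|E_0f-E_1f\|\le\gamma\|f\|$.

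*Proof.* Fix all arguments of $f$ except $\omega_i$, and recall that $f$ does not depend on $x_i$. The functions $\psi_j=\frac2r\mathbf 1[\omega_{i,j}=b]-1$, for $j\in[m]$, are orthogonal and have squared norm at most $2/r$. Also $E_bf-\mathbb E_{\omega_i}f=\langle f,\psi_{x_i}\rangle$. Bessel's inequality gives
$$\mathbb E_{x_i}(E_bf-\mathbb E_{\omega_i}f)^2\le\frac2{rm}\,\mathbb E_{\omega_i}f^2\le(\gamma/2)^2\,\mathbb E_{\omega_i}f^2 .$$
Average over the other arguments and apply the triangle inequality. ∎

For a level-$n$ function $f\ge0$ and $\rho\in\{0,1,*\}^n$, put $H_n=f$ and
$$H_{i-1}=\begin{cases}E_{\rho_i}H_i&\text{if }\rho_i\ne*,\\ \min(E_0H_i,E_1H_i)&\text{if }\rho_i=*.\end{cases}\tag{5}$$
The minimum is pointwise. Define two functions of $x$:
$$V_\rho(f)=H_0,\qquad A(f)=\max\{V_\rho(f):\rho\in\mathcal A\text{ short}\}.$$
Both are monotone and positively homogeneous in $f$.

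**Lemma 7.** The following hold at every $x$.

(a) For every completion $z$ of $\rho$, we have $V_\rho(f)\le\mathbb E[f(\omega)\mid\omega|_x=z]$.

(b) If $g\ge0$, then $V^r_\rho(f+g)\le V^r_\rho(f)+m^n\,\mathbb E_{\mu_r}g$.

(c) If $f(\omega)\le f(\kappa)$ whenever $\omega$ extends $\kappa$, then $V^q_\rho(f)\le V^p_\rho(f)$.

*Proof.* For (a), bound each minimum by its $z_i$ term. For (b), note that on nonnegative functions each $E_b$ is at most $2/r\le m$ times the unconditioned average over $\omega_i$, and apply this at each level.

For (c), couple the conditioned blocks at the two rates so that the block at rate $q$ extends the block at rate $p$. Downward induction on $i$ then gives $H_i^q(\omega_{\le i})\le H_i^p(\kappa_{\le i})$ whenever $\omega_{\le i}$ extends $\kappa_{\le i}$. ∎

### 3.2 Schemes

We read a string $\pi\in\{0,1,*\}^{n-i}$ as a partial assignment to the variables $i+1,\dots,n$. As before, $|\pi|$ counts assigned variables.

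A *scheme* consists of a nonnegative level-$i$ function $F_\pi$ for each $0\le i\le n$ and each such $\pi$, satisfying
$$E_bF_\pi\le F_{*\pi}+F_{b\pi}\qquad(i\ge1,\ b\in\{0,1\}).\tag{6}$$
It is a scheme *for $F$* if its level-$n$ function is at least $F$. A sum of schemes is a scheme. Informally, $F_{b\pi}$ is the part that queries $z_i$ and sees $b$, while $F_{*\pi}$ is the part that does not query $z_i$. Schemes are a block-by-block form of the conical juntas of [GLMWZ16].

**Lemma 8.** Every level-$n$ function $f$ with values in $[0,1]$ has a scheme whose level-0 functions satisfy
$$f_\rho\le V_\rho(f),\qquad\sum_{\rho\in\{0,1,*\}^n}\lambda^{|\rho|}\|f_\rho\|\le2^d.$$

*Proof.* Start from $f$ and put $f_{*\pi}=\min(E_0f_\pi,E_1f_\pi)$ and $f_{b\pi}=E_bf_\pi-f_{*\pi}$. Comparison with (5) gives the first claim. By Lemma 6, $\|f_{*\pi}\|\le(1+\gamma)\|f_\pi\|$ and $\|f_{b\pi}\|\le\gamma\|f_\pi\|$. The second claim now follows from (4). ∎

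The next lemma plays the adversary against an arbitrary scheme. It is the only place where (A2) is used.

**Lemma 9.** Let $F$ be a level-$n$ function with values in $[0,1]$, let $(F_\pi)$ be a scheme for $F$, and let $\rho\in\mathcal A$ be short. There is a function $D(x)\ge0$ with $\|D\|\le2^dM^{-50}$ such that
$$V_\rho(F)\ \le\ D+\sum_{\substack{\pi\in\{0,1,*\}^n\\ \pi\in\mathcal A\text{ or }|\pi|>2d}}F_\pi .$$

*Proof.* Let $H_i$ be given by (5) for $F$ and $\rho$. At level $i$, consider those $\sigma\in\mathcal A$ that extend $\rho$ by at most $d$ further variables, all in $[i]$.

Call $\pi\in\{0,1,*\}^{n-i}$ *$\sigma$-admissible* if $|\pi|>2d$, or if $\pi$ is consistent with $\sigma$ and $\sigma\cup\pi\in\mathcal A$. Define the level-$i$ functions
$$\Phi_i^\sigma=\sum_{\pi\ \sigma\text{-admissible}}F_\pi,\qquad D_i^\sigma=\max(H_i-\Phi_i^\sigma,\,0).$$
We prove by downward induction on $i$ that
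$$\|D_i^\sigma\|\le(1+\gamma+\gamma\lambda)^{n-i}\,\lambda^{|\sigma|-|\rho|-d}.\tag{7}$$
By (4) and (A1), the lemma then follows with $D=D_0^\rho$.

We have $D_n^\sigma=0$. If $|\sigma|-|\rho|=d$, then (7) holds because $D_i^\sigma\le H_i\le1$. So consider $\sigma$ at level $i-1$ with $|\sigma|-|\rho|<d$. In particular $|\sigma|<2d$.

*Case 1: $\rho_i=b\in\{0,1\}$.* If $\pi$ is $\sigma$-admissible, so are $*\pi$ and $b\pi$. By (6), $E_b\Phi_i^\sigma\le\Phi_{i-1}^\sigma$. Hence $D_{i-1}^\sigma\le E_bD_i^\sigma$, and Lemma 6 gives (7).

*Case 2: $\rho_i=*$.* Then $\sigma_i=*$. By (A2), choose $b$ such that $\sigma'=\sigma\cup\{i\mapsto b\}\in\mathcal A$. By (A1), every $\sigma'$-admissible string is $\sigma$-admissible. So $\Phi_i^\sigma=\Phi_i^{\sigma'}+\Psi$, where $\Psi$ sums $F_\pi$ over the strings admissible for $\sigma$ but not for $\sigma'$.

If $\pi$ is $\sigma'$-admissible, then $*\pi$ and $b\pi$ are $\sigma$-admissible. If $\pi$ contributes to $\Psi$, then $\sigma\cup\pi\in\mathcal A$ assigns fewer than $4d\le w$ variables, and its extension by $i\mapsto b$ is not in $\mathcal A$. By (A2), its extension by $i\mapsto1-b$ is in $\mathcal A$. So $*\pi$ and $(1-b)\pi$ are $\sigma$-admissible. Therefore (6) gives
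$$E_b\Phi_i^{\sigma'}+E_{1-b}\Psi\le\Phi_{i-1}^\sigma .$$

Put $G=\min(\Psi,D_i^{\sigma'})$. Then $D_i^{\sigma'}=G+D_i^\sigma$, so $H_i\le\Phi_i^{\sigma'}+G+D_i^\sigma$. Since $H_{i-1}\le E_bH_i$ and $G\le\Psi$,
$$H_{i-1}\le E_b\Phi_i^{\sigma'}+E_{1-b}\Psi+|E_0G-E_1G|+E_bD_i^\sigma .$$
Thus $D_{i-1}^\sigma\le|E_0G-E_1G|+E_bD_i^\sigma$. Now $G$ is a level-$i$ function with $0\le G\le D_i^{\sigma'}$, and $b$ depends only on $\sigma$ and $i$. Lemma 6 gives
$$\|D_{i-1}^\sigma\|\le\gamma\|D_i^{\sigma'}\|+(1+\gamma)\|D_i^\sigma\|,$$
which proves (7). ∎

### 3.3 Squaring

For views $\omega,\omega'$, let $\omega\wedge\omega'$ retain the positions to which both assign the same bit. If $\omega,\omega'\sim\mu_q$ are independent, then $\omega\wedge\omega'\sim\mu_p$. For level-$i$ functions $f,g$, define the level-$i$ function
$$(f\star g)(\kappa)=\mathbb E_{\omega,\omega'\sim\mu_q}[\,f(\omega)g(\omega')\mid\omega\wedge\omega'=\kappa\,].$$
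Here the views have $i$ blocks, and the arguments $x_{i+1},\dots,x_n$ are shared. At level 0, $\star$ is the ordinary product.

The event $\kappa_{i,x_i}=b$ is the event that $\omega_{i,x_i}=b$ and $\omega'_{i,x_i}=b$. Conditioning on it leaves $\omega_i$ and $\omega_i'$ independent. Hence
$$E_b^p(f\star g)=(E_b^qf)\star(E_b^qg).\tag{8}$$

**Lemma 10.** Let $g_1,\dots,g_4$ be $\{0,1\}$-valued functions of the view, and let $g=\max_tg_t$. There is a function $\xi(x)\ge0$ with $\mathbb E_x\xi\le M^{-48}$ such that, at every $x$,
$$A^p(g\star g)\le\Big(M\sum_tA^q(g_t)\Big)^2+\xi .$$

*Proof.* Let $(f_\alpha)$ be the sum of the four schemes given by Lemma 8 at rate $q$. At each level put
$$F_\pi=\sum_{\alpha\cup\beta=\pi}f_\alpha\star f_\beta,$$
where the sum is over consistent pairs of strings at that level. By (8),
$$E_b^pF_\pi\le\sum_{\alpha\cup\beta=\pi}(f_{*\alpha}+f_{b\alpha})\star(f_{*\beta}+f_{b\beta})=F_{*\pi}+F_{b\pi}.$$
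So $(F_\pi)$ is a scheme for $g\star g$ at rate $p$. Apply Lemma 9 to each short $\rho\in\mathcal A$, and call the error term $D_\rho$.

The sum in Lemma 9 consists of products $f_\alpha f_\beta$ with $\alpha\cup\beta\in\mathcal A$ or $|\alpha\cup\beta|>2d$. If both $\alpha$ and $\beta$ are short, the first alternative must hold, and then $\alpha,\beta\in\mathcal A$. So the sum is at most
$$\Big(\sum_{\alpha\in\mathcal A\text{ short}}f_\alpha\Big)^2+2\Big(\sum_{|\alpha|>d}f_\alpha\Big)\Big(\sum_\beta f_\beta\Big).$$
By Lemma 8, the first term is at most $(M\sum_tA^q(g_t))^2$. Let $\xi$ be the second term plus $\sum_\rho D_\rho$. Lemma 8 and Cauchy–Schwarz give
$$\mathbb E\xi\le2(4\cdot2^d)^2M^{-50}+M\cdot2^dM^{-50}\le M^{-48}.\qquad∎$$

### 3.4 Cleaning Bob's inputs

Next we discard a few of Bob's inputs, in the tradition of [Raz85, GGKS20]. A set $Z\subseteq\{0,1\}^J$ *shatters* $W\subseteq J$ if its projection to $W$ is all of $\{0,1\}^W$. Pajor's lemma [Paj85] states that $Z$ shatters at least $|Z|$ subsets of $J$. Shattering of random sets is also used in [GRSS23].

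**Lemma 11.** Let $\mathcal F$ be a family of at most $m^{2n}$ sets of inputs for Bob. There is a set $U$ of inputs with the following properties. Let $h_Y(\omega)$ be 1 if $\omega$ has a completion in $Y\cap U$, and 0 otherwise. Then, at every $x$:

(a) If $Y$ is the set of all inputs, then $A^q(h_Y)\ge1/2$.

(b) For every $Y\in\mathcal F$, we have $A^q(h_Y)\le2^dA^p(h_Y\star h_Y)+m^{-n}$.

*Proof.* Put $\ell=6pmn=3m^{1/5}n$ and $\theta=m^{-2\ell}$. Write $[\kappa]$ for the set of completions of a view $\kappa$. There are at most $(2emn/\ell)^\ell\le m^\ell$ views with $|\kappa|\le\ell$.

Start with all inputs in $U$. While there are $Y\in\mathcal F$ and $|\kappa|\le\ell$ such that $U\cap Y\cap[\kappa]$ is nonempty and has uniform measure less than $\theta$, delete that set from $U$. Each pair $(Y,\kappa)$ is used at most once. So the deleted measure is at most $m^{2n}m^\ell\theta\le m^{-2n}$.

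(a) A uniformly random completion of $\omega\sim\mu_q$ is a uniform input, so $\mathbb E_{\mu_q}(1-h_Y)\le m^{-2n}$. Lemma 7(b) gives $1=A^q(1)\le A^q(h_Y)+m^{-n}$.

(b) Write $h=h_Y$. Suppose $|\kappa|\le\ell$ and $h(\kappa)=1$. Let $J$ be the set of positions that $\kappa$ leaves unassigned. Then $Z=U\cap Y\cap[\kappa]$, viewed as a subset of $\{0,1\}^J$, has density at least $\theta$. By Pajor's lemma, it shatters a uniformly random subset of $J$ with probability at least $\theta$.

Sample $\omega,\omega'\sim\mu_q$ conditioned on $\omega\wedge\omega'=\kappa$. Let $W$ be the set of positions of $J$ assigned by at least one of them. Each position lies in $W$ independently, with probability
$$\frac{2q-3q^2/2}{1-q^2/2}\le2q.$$
If $Z$ shatters $W$, then $h(\omega)=h(\omega')=1$.

Let $t=\lfloor1/(4q)\rfloor\ge1/(5q)$. The union of $t$ independent copies of $W$ contains each position independently with probability at most $1/2$. Subsets of shattered sets are shattered, so $\Pr[W\text{ is shattered}]^t\ge\theta$. Therefore
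$$(h\star h)(\kappa)\ge\theta^{5q}=2^{-30nm^{-1/5}\log m}\ge2^{-d}.$$

We have shown that $h\le2^d\,(h\star h)+\mathbf 1[|\kappa|>\ell]$ pointwise. Since $\ell$ is six times the mean of $|\kappa|$ under $\mu_p$, the Chernoff bound gives $\mu_p(|\kappa|>\ell)\le2^{-\ell}\le m^{-2n}$. Apply Lemma 7(c) to $h$, and then Lemma 7(b). ∎

### 3.5 Small sets of views

The last lemma lets us discretize the chain of sets at a node. It is not needed for rectangle-dags or Boolean circuits, where each chain has at most two members.

**Lemma 12.** If $g$ is a $\{0,1\}$-valued function of the view, then $\mathbb E_x[A^q(g)^2]\le16^d(\mathbb E_{\mu_q}g)^{3/2}$.

*Proof.* Let $(Tg)(x)=\mathbb E_{\mu_q}[g\mid\omega_{i,x_i}\ne*\text{ for all }i]$. Averaging Lemma 7(a) over the completions of $\rho$ gives $A^q(g)\le2^d\,Tg$.

The operator $T$ is the $n$-th tensor power of a one-block operator. The adjoint of that operator sends $\phi:[m]\to\mathbb R$ to $\sum_jc_j\zeta_j$, where $c_j=\phi(j)/(qm)$ and the $\zeta_j$ are independent Bernoulli$(q)$ variables. Suppose $\mathbb E_j\phi(j)^2=1$. Then this sum has mean of absolute value at most 1. Its fourth central moment is at most $3(\sum_jc_j^2)^2=3m^{-2/5}\le\gamma^4$.

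So the adjoint has $L^2\to L^4$ norm at most $1+\gamma$. Such norms multiply under tensor products, by Minkowski's integral inequality. By duality and (4), $\|Tg\|_2\le2^d\|g\|_{4/3}$, and the lemma follows. ∎

### 3.6 Completing the proof

Suppose there is a triangle-dag with at most $M$ nodes. Apply Lemma 11 to the family of all sets $Y_u(x)$, which has at most $Mm^n\le m^{2n}$ members. Write $h_{u,x}=h_{Y_u(x)}$. For fixed $u$ these functions form a chain. If $u$ has children $v,v'$, then $h_{u,x}\le\max(h_{v,x},h_{v',x})$.

**Discretizing the chains.** Put $L=\lceil M^{16}\rceil$. Split the chain at each node into at most $L+1$ classes according to the value of $\lfloor L\,\mathbb E_{\mu_q}h\rfloor$. For each class, let $h^-$ be its smallest member, and let $\delta$ be its largest member minus $h^-$. Then $\delta$ is $\{0,1\}$-valued with $\mathbb E_{\mu_q}\delta\le1/L$. Every member $h$ of the class satisfies $h^-\le h\le\max(h^-,\delta)$.

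For each non-sink node, and each choice of one class at each of its two children, apply Lemma 10 to the four functions $h_v^-,\delta_v,h_{v'}^-,\delta_{v'}$. All these functions are fixed before $x$ is chosen.

**Choosing $x$.** Let $x$ be uniform. The error terms $\xi$ have total expectation at most $M(L+1)^2M^{-48}\le9M^{-15}$. By Lemma 12, the sum of $A^q(\delta)^2$ over all nodes and classes has expectation at most
$$M(L+1)16^dL^{-3/2}\le2\cdot16^dM^{-7}.$$
By Markov's inequality, there is an $x$ at which every $\xi$ is at most $M^{-4}$ and every $A^q(\delta)$ is at most $M^{-3}$. Fix this $x$, and let $a_u$ be the value of $A^q(h_{u,x})$ at $x$.

**Induction.** We claim that $a_u\le M^{-3}$ for every node $u$.

Let $u$ be a sink with output $o$, and let $\rho\in\mathcal A$. By (A3), $\rho$ has a completion $z$ for which $o$ is invalid. No view with $\omega|_x=z$ has a completion in $Y_u(x)$. By Lemma 7(a), $a_u=0$.

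Now let $u$ have children $v,v'$ that satisfy the claim. Take the classes containing $h_{v,x}$ and $h_{v',x}$. Each of the four associated functions has $A^q\le M^{-3}$ at $x$, and their maximum $g$ satisfies $h_{u,x}\le g$. Lemmas 11(b) and 10 give
$$a_u\le2^dA^p(g\star g)+m^{-n}\le2^d\big((4M^{-2})^2+M^{-4}\big)+m^{-n}\le M^{-3}.$$

At the root, the claim contradicts Lemma 11(a). This proves Theorem 2. ∎

## 4. Proof of Theorem 3

The reductions below are standard [GP18, GKRS19, GGKS20]. We include them to show that every size stays linear.

**The search problem.** Take an explicit family of $\Delta$-regular expanders $(V,E)$, with $\Delta$ constant. Thus, for a constant $\eta>0$, the edge boundary satisfies $|\partial T|\ge\eta|T|$ whenever $|T|\le|V|/2$. Identify $E$ with $[n]$, and fix bits $c_v$ with odd sum. The Tseitin equations
$$\sum_{e\ni v}z_e=c_v\pmod2\qquad(v\in V)$$
are inconsistent. Let $S$ be the problem of finding a vertex whose equation fails.

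**The adversary.** Put $w=\lfloor\eta|V|/4\rfloor$. Let $\mathcal A$ consist of those $\sigma$ with $|\sigma|\le w$ such that
$$\sum_{e\in\partial T}\sigma_e=\sum_{v\in T}c_v\pmod 2$$
whenever $|T|\le|V|/4$ and $\sigma$ assigns all of $\partial T$. This family contains the empty assignment and satisfies (A1). Taking $T=\{v\}$ gives (A3).

For (A2), suppose that assigning a new edge $e$ completes the boundaries of two such sets $T$ and $T'$. Then $\sigma$ already assigns all of $\partial(T\triangle T')$. Since $|T\triangle T'|\le|V|/2$, expansion gives $|T\triangle T'|\le w/\eta\le|V|/4$. So the equation for $T\triangle T'$ holds. It is the sum of the equations for $T$ and $T'$, so these demand the same value for $e$.

Since $w=\Omega(n)$, Theorem 2 applies with a constant $m$, which we take to be a power of two. Every triangle-dag for $S\circ\mathrm{IND}_m$ then has $2^{\Omega(n)}$ nodes.

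**Part 1.** For each vertex $v$ and each choice $\alpha$ of pointers $\alpha_e\in[m]$ on its edges, consider the equation
$$\sum_{e\ni v}y_{e,\alpha_e}=c_v\pmod2 .$$
There are $N=|V|m^\Delta=\Theta(n)$ such equations $(v,\alpha)$. Let $f$ take a subset of them as input, and output 1 exactly when the subset is inconsistent. This function is monotone, and Gaussian elimination computes it in polynomial time.

Let $I_x$ be the set of $|V|$ equations whose pointers agree with $x$. Let $I^y$ be the set of all equations that $y$ satisfies. Then $f(I_x)=1$ and $f(I^y)=0$.

A monotone real circuit has gates that compute arbitrary nondecreasing real functions of at most two inputs. Take any such circuit that outputs 1 on every $I_x$ and 0 on every $I^y$. For each gate $u$, put
$$Y_u(x)=\{y:u(I^y)<u(I_x)\}.$$
These sets form a chain, and at the output gate they contain every $y$. Monotonicity gives the covering condition. At the input $(v,\alpha)$, membership $y\in Y_u(x)$ means that $x$ agrees with $\alpha$ and $y$ violates the equation, so $v$ is a valid output. The circuit is therefore a triangle-dag, and it has size $2^{\Omega(N)}$.

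**Part 2.** Given a set $I$ of equations, form a graph on all $N$ pairs $(v,\alpha)$. Join $(v,\alpha)$ to $(v',\alpha')$ if both lie in $I$, $v\ne v'$, and $\alpha,\alpha'$ agree on shared edges. Each edge of this graph is either always absent or the AND of two input bits.

The graph of $I_x$ has a $|V|$-clique. The graph of $I^y$ has none, since such a clique would define an $x$ for which $y|_x$ satisfies every Tseitin equation. So a circuit for $|V|$-clique, with $O(N^2)$ extra gates, separates the sets $I_x$ from the sets $I^y$. The argument of Part 1 applies.

**Part 3.** Encode each $x_e$ in binary. For each $(v,\alpha)$, write as a CNF the statement "if $x$ agrees with $\alpha$, then $y$ satisfies the equation $(v,\alpha)$". The conjunction is unsatisfiable, has constant width, and has $O(N)$ variables and clauses.

For a line $u$ of a cutting planes refutation, let $Y_u(x)$ be the set of $y$ such that $(x,y)$ violates $u$. These sets form a chain because $u$ is a linear inequality. Each derived line follows from at most two earlier lines, and the last line is violated everywhere. A violated initial clause identifies a valid output. So the refutation is a triangle-dag and has $2^{\Omega(N)}$ lines. ∎

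## 5. Proof of Theorem 4

For nonempty $Y\subseteq\{0,1\}^J$ and $P\subseteq J$, let $k(P,Y)$ be the least codimension of a subcube contained in the projection of $Y$ to $P$. Let $\mu(Y)$ be the density of $Y$. The following induction is in the style of Talagrand [Tal95].

**Lemma 13.** Let $P$ contain each element of $J$ independently with probability $p\in(0,1/2)$, and put $\lambda=1/(2p)$. Then $\mathbb E\,\lambda^{k(P,Y)}\le1/\mu(Y)$.

*Proof.* The case $J=\emptyset$ is trivial. Otherwise pick $j\in J$, with slices $Y^0,Y^1$. For some $t\in[0,1]$,
$$\mu(Y^0\cup Y^1)=(1+t)\mu(Y),\qquad\mu(Y^0\cap Y^1)=(1-t)\mu(Y).$$
Let $Y^b$ be the larger slice, so that $\mu(Y^b)\ge\mu(Y)$. Put $P'=P\setminus\{j\}$.

If $j\notin P$, then $k(P,Y)=k(P',Y^0\cup Y^1)$. If $j\in P$, then $k(P,Y)\le1+k(P',Y^b)$, and also $k(P,Y)\le k(P',Y^0\cap Y^1)$ when $t<1$. By induction,
$$\mu(Y)\,\mathbb E\,\lambda^{k(P,Y)}\le\frac{1-p}{1+t}+p\min\Big(\lambda,\frac1{1-t}\Big).$$
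If $t\ge1-2p$, the right side is at most $1/2+p\lambda=1$. If $t\le1-2p$, it is at most $\frac{1-(1-2p)t}{1-t^2}\le1$. ∎

Define $p<1/2$ by $1-p=2^{-1/(1+\varepsilon/2)}$, and take $J=[n]\times[m]$. Since $n\le2^{m/(1+\varepsilon)}$, we have $n(1-p)^m\to0$ as $m\to\infty$. So for $m\ge m_0$, the set $P$ meets every block with probability at least $\lambda^{-1/2}$.

Condition on this event and pick a uniformly random element of $P$ in each block. This gives a uniform $x\in[m]^n$, which we identify with a subset of $P$. Projecting a subcube does not increase its codimension, so $k(x,Y)\le k(P,Y)$. Hence $\mathbb E_x\lambda^{k(x,Y)}\le\lambda^{1/2}2^\Delta$.

Some $x\in X$ therefore has $k(x,Y)\le\frac12+2\Delta/\log\lambda$. Since $k(x,Y)$ is an integer, it is at most $4\Delta/\log\lambda$. ∎

## References

- [AB87] N. Alon, R. Boppana. The monotone circuit complexity of Boolean functions. *Combinatorica*, 1987.
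- [AD08] A. Atserias, V. Dalmau. A combinatorial characterization of resolution width. *JCSS*, 2008.
- [And85] A. Andreev. On a method for obtaining lower bounds for the complexity of individual monotone functions. *Doklady*, 1985.
- [BK23] P. Beame, S. Koroth. On disperser/lifting properties of the Index and Inner-Product functions. ITCS 2023; arXiv:2211.17211.
- [BM25] J. Błasiok, L. Meierhöfer. Hardness of clique approximation for monotone circuits. CCC 2025.
- [CFMSY26] B. Cavalar, T. Fabris, P. Mukhopadhyay, S. Srinivasan, A. Yehudayoff. Derandomized sunflowers and radical lower bounds. arXiv:2611.23109.
- [CKR22] B. Cavalar, M. Kumar, B. Rossman. Monotone circuit lower bounds from robust sunflowers. *Algorithmica*, 2022.
- [dRV25] S. de Rezende, M. Vinyals. Lifting with colourful sunflowers. CCC 2025.
- [GGKS20] A. Garg, M. Göös, P. Kamath, D. Sokolov. Monotone circuit lower bounds from resolution. *Theory of Computing*, 2020.
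- [GKRS19] M. Göös, P. Kamath, R. Robere, D. Sokolov. Adventures in monotone complexity and TFNP. ITCS 2019.
- [GLMWZ16] M. Göös, S. Lovett, R. Meka, T. Watson, D. Zuckerman. Rectangles are nonnegative juntas. *SICOMP*, 2016.
- [GP18] M. Göös, T. Pitassi. Communication lower bounds via critical block sensitivity. *SICOMP*, 2018.
- [GPW18] M. Göös, T. Pitassi, T. Watson. Deterministic communication vs. partition number. *SICOMP*, 2018.
- [GRSS23] M. Göös, A. Riazanov, A. Sofronova, D. Sokolov. Top-down lower bounds for depth-four circuits. FOCS 2023.
- [HR00] D. Harnik, R. Raz. Higher lower bounds on monotone size. STOC 2000.
- [LMMPZ22] S. Lovett, R. Meka, I. Mertz, T. Pitassi, J. Zhang. Lifting with sunflowers. ITCS 2022.
- [Paj85] A. Pajor. *Sous-espaces $\ell_1^n$ des espaces de Banach.* Hermann, 1985.
- [PR17] T. Pitassi, R. Robere. Strongly exponential lower bounds for monotone computation. STOC 2017.
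- [Rao26] A. Rao. Monotone circuit lower bounds from spread matchings. ECCC TR26-129.
- [Raz85] A. Razborov. Lower bounds on the monotone complexity of some Boolean functions. *Doklady*, 1985.
- [RM99] R. Raz, P. McKenzie. Separation of the monotone NC hierarchy. *Combinatorica*, 1999.
- [Tal95] M. Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. *Publ. Math. IHÉS*, 1995.
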